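# Bounded second derivatives for the planar Abelian sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Away from the initial chips, the odometer of the Abelian sandpile on $\mathbb Z^2$ has bounded Laplacian. Linear theory therefore controls its second differences up to a logarithm. We remove the logarithm, for every initial configuration and up to the boundary of the toppled set.

We also determine the optimal regularity of the Pegden–Smart limit of the single-source sandpile. The logarithmic potential of the limiting density is $C^{1,1}$ in the whole plane, including at the source.

## 1. Introduction

We study the optimal regularity of the Abelian sandpile [BTW] on the square lattice. Place $\sigma(x)$ chips at each $x\in\mathbb Z^2$, with $n$ chips in all. A site with at least four chips topples, sending one chip to each neighbor, until no such site remains. The *odometer* $u(x)$ counts the topplings at $x$. With
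$$Lu(x)=\sum_{y\sim x}\big(u(y)-u(x)\big),$$
the final configuration is $\sigma+Lu\in\{0,1,2,3\}$. By the least action principle [FLP], $u$ is the smallest function satisfying
$$u:\mathbb Z^2\to\mathbb Z,\qquad u\ge0,\qquad \sigma+Lu\le3. \tag{1.1}$$

Our question is whether the individual second differences of $u$ are bounded at its natural scale. A bound on $Lu$ does not suffice. The nearest integer to $x_1x_2\log(|x|/R)$ has bounded Laplacian and oscillation $O(R^2)$ on a square of side $R$, but its second differences at the origin are of order $\log R$.

The question has a continuum form. Let $u_n$ be the odometer of $n$ chips at the origin. Pegden and Smart [PS1] proved that $n^{-1}u_n([\sqrt n\,x])$ converges, locally uniformly away from $0$, to a compactly supported function $v\ge0$, and that
$$\Delta v=s-\delta_0,\qquad 0\le s\le3,$$
where $s$ is the weak-$*$ limit of the final configurations. Thus
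$$v=-\frac1{2\pi}\log|x|+w,\qquad w(x)=\frac1{2\pi}\int\log|x-y|\,s(y)\,dy. \tag{1.2}$$
Calderón–Zygmund theory gives $D^2w\in\mathrm{BMO}$. We ask whether $D^2w\in L^\infty$.

Write $\nabla_iu(x)=u(x+e_i)-u(x)$, and let $|\nabla^ku(x)|$ be the largest modulus of a $k$-fold difference at $x$. Let $Q_R(z)=\{x\in\mathbb Z^2:|x-z|_\infty\le R\}$, $Q_R=Q_R(0)$ and $\partial Q_R=Q_R\setminus Q_{R-1}$. Constants $C$ are absolute unless stated otherwise.

**Definition 1.1.** Let $F\subset\mathbb Z^2$. A function $u:\mathbb Z^2\to\mathbb Z$ belongs to $\mathcal S(F)$ if

1. $Lu\le3$ on $F$;
2. every finite nonempty $S\subset F$ contains a site $x$ with $Lu(x)\ge\deg_S(x)$, the number of neighbors of $x$ in $S$.

These conditions say that $Lu$ is stable and recurrent in the sense of Dhar [D]. Taking $S$ to be a point shows that $Lu\ge0$ on $F$.

**Theorem I.** *If $R\ge2$ and $u\in\mathcal S(Q_R(z))$, then*
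$$|\nabla^2u(z)|\le C\Big(1+R^{-2}\operatorname*{osc}_{Q_R(z)}u\Big).$$

**Theorem II.** *Let $u$ be the odometer of any configuration $\sigma\ge0$ of $n\ge1$ chips, and let $d(x)=1+\operatorname{dist}_\infty(x,\operatorname{supp}\sigma)$. Then*
$$|\nabla^2u(x)|\le C\big(1+n\,d(x)^{-2}\big)\qquad\text{for all }x\in\mathbb Z^2.$$

**Theorem III.** *The potential $w$ in (1.2) has Lipschitz gradient in $\mathbb R^2$.*

Theorem III is optimal. The density $s$ is at least $2$ a.e. in $\{v>0\}$ (see [LPS1], [LPS2]) and vanishes a.e. elsewhere, so $w\notin C^2$.

Ostojic [O] and Dhar, Sadhu and Chandra [DSC] described patterns of this kind near the source heuristically, using the coordinate $1/z^2$, where $z=x_1+ix_2$. Differentiating (1.2) shows that this coordinate gives the Hessian with a bounded error.

**Corollary to Theorem III.** *Almost everywhere, $4v_{zz}=1/(\pi z^2)+O(1)$. Hence, for large $|a|$, a patch on which $4v_{zz}=a$ lies within $C|a|^{-3/2}$ of the points $\pm(\pi a)^{-1/2}$.*

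To our knowledge, no bound on the Hessian beyond the linear theory was available, on the lattice or in the limit. The closest work is that of Levine, Pegden and Smart. They constructed explicit $C^{1,1}$ solutions of the equation satisfied by $v$ [LPS1] and identified that equation with an Apollonian circle packing [LPS2]. The equation is neither uniformly elliptic nor convex. Aleksanyan and Shahgholian [AS] proved that the limit shape has Lipschitz boundary, and Pegden and Smart [PS2] proved stability of the patterns where the limit is quadratic.

Several ingredients below are known. Lemma 2.2 is the usual comparison principle for sandpiles (cf. [PS2]). The passage to the free boundary follows the obstacle problem [Ca]. Counting nodal sectors and degrees is a classical planar device [R], [HW], and Lemma 5.2 is an instance of it. We also use the hodograph transformation [B], and differences over periods as in [MS]. The main new steps are the monodromy argument of Section 3 and the estimate of Section 6. Both are two-dimensional, and we make no claim in higher dimensions.

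*Plan of the paper.* Section 2 collects the lattice tools. Sections 3 and 4 prove Theorems I and II. Section 5 contains three lemmas in the continuum. Section 6 uses them to prove an estimate that is uniform in a large harmonic background. Section 7 applies this estimate to the single-source limit.

## 2. The maximum principle on the lattice

We begin with the linear estimates.

**Lemma 2.1.** *Let $R\ge100$, let $u:Q_R\to\mathbb R$ satisfy $|Lu|\le A$ in $Q_{R-1}$, and put $K=A+R^{-2}\operatorname{osc}_{Q_R}u$. Then*
$$|\nabla u|\le CKR,\qquad|\nabla^3u|\le CK\qquad\text{in }Q_{R/2}.$$
*If $u\ge0$, then also $u\le C(u(0)+AR^2)$ in $Q_{R/2}$.*

*Proof.* Let $\mathfrak a$ be the potential kernel, normalized by $L\mathfrak a=\delta_0$. It satisfies $|\nabla^k\mathfrak a(x)|\le C(1+|x|)^{-k}$ for $k=1,2,3$. For this, and for the difference and Harnack estimates used next, see [LL, Chapters 4 and 6]. Set
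$$p(x)=\sum_{y\in Q_{R-1}}\big(\mathfrak a(x-y)-\mathfrak a(-y)\big)Lu(y).$$
In $Q_R$ we have $|p|\le CAR^2$, $|\nabla p|\le CAR$ and $|\nabla^3p|\le CA$. The function $u-p$ is discrete harmonic with oscillation at most $CKR^2$. Hence $|\nabla^k(u-p)|\le CKR^{2-k}$ in $Q_{R/2}$. For the last assertion, apply Harnack's inequality to $u-p+CAR^2$. ∎

Connectedness in $\mathbb Z^2$ always refers to nearest neighbors.

**Lemma 2.2.** *Let $u,g\in\mathcal S(Q_r)$ and $W=u-g$. Every component of $\{W>0\}\cap Q_r$, and every component of $\{W<0\}\cap Q_r$, meets $\partial Q_r$.*

*Proof.* Suppose a component of $\{W>0\}\cap Q_r$ lies in $Q_{r-1}$. Let $S$ be the set on which $W$ attains its maximum over that component. Since $W$ is integer valued, it drops by at least one along each edge leaving $S$. Thus on $S$,
$$Lu=Lg+LW\le3-(4-\deg_S)<\deg_S.$$
This contradicts Definition 1.1. For $\{W<0\}$, exchange $u$ and $g$. ∎

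**Lemma 2.3.** *In Lemma 2.2, let $r\ge2$ and $W(0)=0$. Let $P\in\partial Q_1$, and let $P^\perp$ be its rotation by a right angle. If*
$$W(\pm P)>0,\qquad W(\pm P^\perp)<0,$$
*then $P$ and $-P$ lie in different components of $\{W>0\}\cap Q_r$.*

*Proof.* Otherwise join them by a lattice path in this set. Close the path with the straight segment $[-P,P]$, obtaining a closed curve $\Sigma$.

A lattice edge that meets $[-P^\perp,P^\perp]$ has an endpoint in $\{0,\pm P^\perp\}$, where $W\le0$. So this segment meets $\Sigma$ only at $0$, where it crosses transversally. The winding numbers of $\Sigma$ about $P^\perp$ and $-P^\perp$ therefore differ by one.

By Lemma 2.2, each of these two points is joined to $\partial Q_r$ by a lattice path in $\{W<0\}$. Such a path misses $\Sigma$, and it can be continued to infinity outside the square. Both winding numbers are thus zero, a contradiction. ∎

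## 3. Proof of Theorem I

We may assume $z=0$ and $R\ge100$. Put
$$K=1+R^{-2}\operatorname*{osc}_{Q_R}u,\qquad r=\lfloor R/2\rfloor .$$
For $m\in\mathbb Z^2$, let
$$p_m(x)=m_1(x_1^2-x_2^2)+m_2x_1x_2.$$
This function is integer valued and $Lp_m=0$.

By Lemma 2.1 the third differences of $u$ near $0$ are $O(K)$. So on $Q_2$ the function $u$ is within $CK$ of a quadratic polynomial. The Laplacian of that polynomial is $O(K)$, and its gradient at $0$ is $O(KR)$. Rounding its coefficients, we find $m^0\in\mathbb Z^2$ and an affine function $\ell$ with integer coefficients such that
$$\ell(0)=u(0),\qquad|\nabla\ell|\le CKR,\qquad|u-\ell-p_{m^0}|\le CK\quad\text{on }Q_2. \tag{3.1}$$
It suffices to prove that $|m^0|\le CK$.

We will compare $u$ with a closed chain of functions whose Hessians go once around that of $p_{m^0}$. Near the origin, the two positive sectors of the difference are exchanged. On $\partial Q_r$ they stay in place if $|m^0|$ is large.

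*Step 1. Ordered chains.* Set
$$g_m=\ell+p_m+x_1^2+\tfrac12x_2(x_2+1),$$
so that $Lg_m=3$. We pass from $g_m$ to $g_{m+e_1}$ by adding in turn
$$-\tfrac12x_2(x_2+1),\qquad\tfrac12x_1(x_1+1),\qquad-\tfrac12x_2(x_2-1),\qquad\tfrac12x_1(x_1-1).$$
We pass from $g_m$ to $g_{m+e_2}$ by adding in turn
$$-\big\lfloor(x_1-x_2)^2/4\big\rfloor,\qquad\big\lfloor(x_1+x_2)^2/4\big\rfloor,$$
whose sum is $x_1x_2$. Each of these six increments is integer valued, vanishes at $0$, and has one sign on $\mathbb Z^2$.

In the first chain the Laplacians are the constants $2$ and $3$. In the second chain the middle function has Laplacian $3$ where $x_1+x_2$ is even and $1$ where it is odd.

All these functions belong to $\mathcal S(\mathbb Z^2)$. For the constants, the leftmost site in the top row of a finite set $S$ has $\deg_S\le2$. For the checkerboard, an even site in the top row has $\deg_S\le3$. If the top row has no even site, then all of its sites have $\deg_S\le1$.

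*Step 2. Signs near the origin.* Let $\rho$ be a positive integer. Let $k$ run once counterclockwise around $\partial Q_\rho$, starting at $(\rho,-\rho)$. Join consecutive functions $g_{m^0-k}$ by the chains of Step 1, read forwards or backwards.

This gives a sequence $g^0,g^1,\dots,g^N=g^0$ in $\mathcal S(\mathbb Z^2)$ in which any two consecutive terms are ordered. Put $W^j=u-g^j$. Then $W^j(0)=0$. If $g^j$ belongs to a chain with endpoint $g_{m^0-k}$, then (3.1) gives
$$|W^j-p_k|\le C_1K\quad\text{on }Q_1,$$
with $C_1$ independent of $\rho$. Fix $\rho=\lfloor C_1K\rfloor+1$.

To each closed side of $\partial Q_\rho$, in the order traversed, assign a point $P$:

| side | $k_1=\rho$ | $k_2=\rho$ | $k_1=-\rho$ | $k_2=-\rho$ |
|---|---|---|---|---|
| $P$ | $(1,0)$ | $(1,1)$ | $(0,1)$ | $(-1,1)$ |

On each side, $p_k(\pm P)=\rho$ and $p_k(\pm P^\perp)=-\rho$. Hence
$$W^j(\pm P)>0>W^j(\pm P^\perp) \tag{3.2}$$
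for every $j$ belonging to that side. At a corner, (3.2) holds for both assigned points.

*Step 3. Signs on $\partial Q_r$.* Write $-p_{m^0}=\mu|x|^2\cos2\vartheta$, where $\vartheta$ is the polar angle from a suitable direction and $\mu\ge|m^0|/2$. By Lemma 2.1, (3.1) and $\rho\le CK$,
$$W^j=\mu|x|^2\cos2\vartheta+E^j,$$
where $E^j(0)=0$ and $E^j$ changes by at most $C_2Kr$ along each edge of $Q_r$. In particular $|E^j|\le2C_2Kr^2$.

Suppose, for a contradiction, that $\mu>8C_2K$. Then on $\partial Q_r$ the function $W^j$ has the sign of $\cos2\vartheta$ wherever $|\cos2\vartheta|\ge\frac14$.

Let $\tau$ be the counterclockwise unit tangent to the boundary of the square. Its polar components satisfy $\tau_\vartheta\ge1/\sqrt2\ge|\tau_{\rm rad}|$, and
$$\partial_\tau\big(\mu|x|^2\cos2\vartheta\big)=2\mu|x|\big(\tau_{\rm rad}\cos2\vartheta-\tau_\vartheta\sin2\vartheta\big).$$
On each of the four arcs where $|\cos2\vartheta|\le\frac12$, this derivative has a fixed sign and modulus at least $\mu r/2>C_2Kr$. So $W^j$ is strictly monotone along each such arc.

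Along one edge of $\partial Q_r$, $\cos2\vartheta$ varies by at most $2/r<\frac14$. An edge joining $\{W^j>0\}$ to $\{W^j\le0\}$ must therefore lie in one of the four arcs, and each arc contains at most one such edge.

Fix $y\in\partial Q_r$ with $\cos2\vartheta(y)\ge\frac12$. We conclude that, for every $j$, the set $\{W^j>0\}\cap\partial Q_r$ consists of two arcs, one containing $y$ and the other containing $-y$.

*Step 4. Monodromy.* By Lemma 2.2 and Step 3, each component of $\{W^j>0\}\cap Q_r$ contains $y$ or $-y$. By (3.2) and Lemma 2.3, there are at least two components. So there are exactly two. Label them $+$ and $-$ according as they contain $y$ or $-y$.

Since $g^j$ and $g^{j+1}$ are ordered, one of the sets $\{W^j>0\}$, $\{W^{j+1}>0\}$ contains the other. Each component of the smaller set lies in the component of the larger set with the same label. A point belonging to both sets therefore has the same label in both.

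Now follow the point $P$ of Step 2. Its label is constant along each side. At each of the first three corners reached, the old and the new $P$ are neighbors and both are positive, so the label is again unchanged. At the final corner, $(-1,1)$ and $(-1,0)$ are positive neighbors.

Thus $(1,0)$ and $(-1,0)$ have the same label for $W^0=W^N$. This contradicts Lemma 2.3. Hence $|m^0|\le16C_2K$, and Theorem I follows from (3.1). ∎

## 4. Proof of Theorem II

First we show that
$$u\in\mathcal S\big(\{u>0\}\setminus\operatorname{supp}\sigma\big). \tag{4.1}$$
Suppose $Lu\le\deg_S-1$ throughout a finite nonempty subset $S$ of this set. Then $L(u-1_S)\le3$ on $S$ and $L(u-1_S)\le Lu$ elsewhere. So $u-1_S$ satisfies (1.1), contrary to the minimality of $u$.

The final configuration $\bar\sigma=\sigma+Lu$ satisfies $0\le\bar\sigma\le3$ and has total mass $n$. Since $u$ has finite support, $u=\mathfrak a*(\bar\sigma-\sigma)$. Consequently
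$$|\nabla u(y)|\le C\sqrt n+Cn/d(y). \tag{4.2}$$
This proves the theorem when $d(x)\le1000$.

Otherwise put $R=\lfloor d(x)/2\rfloor$. Then $\sigma=0$ on $Q_R(x)$, and (4.2) gives
$$\operatorname*{osc}_{Q_R(x)}u\le C(R^2+n).$$
Let $t=\operatorname{dist}_\infty(x,\{u=0\})$.

If $t\ge R/100$, apply Theorem I and (4.1) on the square of radius $\lfloor R/100\rfloor-1$ about $x$.

If $t<R/100$, choose a zero $x^0$ of $u$ at distance $t$ from $x$. The square $Q_{4t+100}(x^0)$ lies in $Q_R(x)$. The last assertion of Lemma 2.1 gives
$$0\le u\le C(1+t)^2\quad\text{on }Q_{t+2}(x).$$
For $t\le2$ this already bounds $|\nabla^2u(x)|$. For $t\ge3$, apply Theorem I on $Q_{t-1}(x)$. ∎

## 5. Auxiliary lemmas in the continuum

Identify $\mathbb R^2$ with $\mathbb C$. We consider the equation
$$\Delta u=\gamma(4u_{zz}),\qquad 4u_{zz}=u_{11}-u_{22}-2iu_{12}, \tag{5.1}$$
where $\gamma:\mathbb C\to[-3,3]$ is $1$-Lipschitz. The Lipschitz condition is exactly degenerate ellipticity.

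A continuous function $u$ is a *viscosity solution* if, for every $\phi\in C^2$, we have $\Delta\phi\ge\gamma(4\phi_{zz})$ at local maxima of $u-\phi$, and the reverse inequality at local minima.

In this section we assume that $\gamma$ is smooth with $|\nabla\gamma|\le\kappa<1$. Denoting its variable by $a$, we have $|\gamma_a|=|\gamma_{\bar a}|\le\kappa/2$. No estimate will depend on $\kappa$ or on the smoothness of $\gamma$.

**Lemma 5.1** (see [AIM, Chapters 5 and 15]). *Let $F$ be a smooth nonconstant solution, in a plane domain, of*
$$F_{\bar z}=\mu F_z+\nu\overline{F_z}, \tag{5.2}$$
*where $\mu,\nu$ are smooth and $\sup(|\mu|+|\nu|)<1$. For each $c\in\mathbb C$, the zeros of $F-c$ are isolated and have positive index. The index is one exactly when $dF\ne0$, and then the Jacobian is positive.*

In particular, if $F-F(z_0)$ winds once on a circle about $z_0$, and (5.2) holds near the enclosed closed disc, then $dF(z_0)\ne0$.

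For a smooth solution $u$ of (5.1), write $f=4u_z$ and $g=4u_{zz}$. Then
$$df=g\,dz+\gamma(g)\,d\bar z. \tag{5.3}$$

**Lemma 5.2.** *Let $u$ be a smooth solution of (5.1) near $\overline{B_\rho(z_0)}$. Suppose that, for some $m\in\mathbb C$,*
$$|f(z)-f(z_0)-m(z-z_0)|\le A\rho\quad\text{on }\partial B_\rho(z_0).$$
*Then $|g(z_0)-m|\le A+3$.*

*Proof.* Let $a=g(z_0)$ and $F=f-az-\gamma(a)\bar z$. Then $F_z=g-a$ and $F_{\bar z}=\gamma(g)-\gamma(a)$. So $dF(z_0)=0$, and (5.2) holds with
$$\mu=\bar\nu=\int_0^1\gamma_a\big(a+t(g-a)\big)\,dt.$$
On the circle, $F-F(z_0)$ differs from $(m-a)(z-z_0)$ by at most $(A+3)\rho$. If $|m-a|>A+3$, it winds once, contrary to Lemma 5.1. ∎

The next lemma concerns the linear system that replaces (5.1) when the Hessian is taken as the independent variable.

**Lemma 5.3.** *Let $\rho\ge12$, and let $V,Z$ be smooth complex functions near $\overline{B_\rho(a_0)}$ with*
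$$dV=-Z\,da-\bar Z\,d\gamma. \tag{5.4}$$
*Then $|Z(a_0)|\le4\rho^{-1}\sup_{B_\rho(a_0)}|V|$.*

*Proof.* Put $Z_0=Z(a_0)$, $Y=Z_0-Z$ and $F=V+Z_0a+\bar Z_0\gamma$. Then
$$F_a=Y+\gamma_a\bar Y,\qquad F_{\bar a}=\gamma_{\bar a}\bar Y.$$
The real-linear map $Y\mapsto F_a$ is invertible, and $|F_a|\ge(1-\kappa/2)|Y|$. Thus $F$ satisfies (5.2) with smooth coefficients and $|\mu|+|\nu|\le\kappa/(2-\kappa)$. Also $dF(a_0)=0$.

On $\partial B_\rho(a_0)$, the function $F-F(a_0)$ differs from $Z_0(a-a_0)$ by at most $2\sup|V|+6|Z_0|$. By Lemma 5.1 it cannot wind once. Hence $\rho|Z_0|\le2\sup|V|+6|Z_0|$. ∎

## 6. An estimate uniform in the harmonic background

Near the source, a rescaling of $v$ is a bounded perturbation of a very large harmonic function. Lemma 5.2 controls the Hessian of this perturbation only up to a logarithm. We remove that logarithm using the periodicity of $\gamma$.

**Theorem IV.** *Let $\gamma:\mathbb C\to[-3,3]$ be $1$-Lipschitz, with periods $4$ and $4i$. Let $u\in C(\overline{B_1})$ be a viscosity solution of (5.1) in $B_1$. Let $H$ be harmonic in $B_1$, with $|u-H|\le M$. Suppose the holomorphic function $\varphi=4H_z$ satisfies*
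$$|\varphi''-\Lambda|\le|\Lambda|/10\quad\text{in }B_1 \tag{6.1}$$
*for some $\Lambda\in\mathbb C$. Then $u\in C^{1,1}(B_{1/20})$ and*
$$|D^2(u-H)|\le C(M)\quad\text{a.e. in }B_{1/20}.$$

*Proof.* In this proof, constants depend only on $M$.

*Step 0. Reduction to smooth solutions.* Mollify $\gamma$ at scale $\varepsilon$ and multiply by $1-\varepsilon$. The result $\gamma_\varepsilon$ is periodic, satisfies the assumptions of Section 5, and has $|\gamma_\varepsilon-\gamma|\le4\varepsilon$.

The corresponding equation is smooth and uniformly elliptic in two variables. It therefore has a smooth solution $u_\varepsilon$ whose boundary values are within $\varepsilon$ of those of $u$ [GT, §17.3].

By the viscosity inequalities, $u-u_\varepsilon+2\varepsilon|z|^2$ has no interior maximum and $u-u_\varepsilon-2\varepsilon|z|^2$ has no interior minimum. Thus $|u-u_\varepsilon|\le3\varepsilon$. We may therefore assume that $u$ and $\gamma$ are as in Section 5.

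*Step 1. An estimate with a logarithm.* Let $\omega=f-\varphi=4(u-H)_z$. Since $|\Delta u|\le3$, we have $|\omega|\le C$ in $B_{7/8}$. Since $\omega_{\bar z}=\Delta u$,
$$\omega(z)=\omega_0(z)+\frac1\pi\int_{B_{7/8}}\frac{\Delta u(\xi)}{z-\xi}\,dA(\xi),$$
with $\omega_0$ holomorphic and bounded in $B_{7/8}$.

Put $\lambda=\max(|\Lambda|,8)$ and $\rho=1/\lambda$. For $|z|\le\frac12$, define
$$m(z)=\omega_0'(z)-\frac1\pi\int_{B_{7/8}\setminus B_{2\rho}(z)}\frac{\Delta u(\xi)}{(z-\xi)^2}\,dA(\xi).$$
Estimate the Cauchy kernel directly in $B_{2\rho}(z)$, and by Taylor's formula outside. This gives
$$|\omega(z')-\omega(z)-m(z)(z'-z)|\le C\rho\quad\text{for }|z'-z|\le\rho.$$
For $z,z'\in\overline{B_{1/2}}$ we also have
$$|m(z)|\le C\log\lambda,\qquad|m(z)-m(z')|\le C\log(2+\lambda|z-z'|).$$
For the second bound, split the integrals at distance $2|z-z'|+4\rho$ from $z$.

The Taylor remainder of $\varphi$ on $B_\rho(z)$ is at most $\lambda\rho^2=\rho$. Lemma 5.2 therefore gives $|g-\varphi'-m|\le C$. So $E=g-\varphi'$ satisfies, in $\overline{B_{1/2}}$,
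$$|E(z)|\le C\log\lambda,\qquad|E(z)-E(z')|\le C\log(2+\lambda|z-z'|). \tag{6.2}$$
Since $|\Delta(u-H)|\le3$, it remains to bound $E$ in $B_{1/20}$. By (6.2) we may assume that $\lambda=|\Lambda|$ is as large as we wish.

*Step 2. The hodograph transformation.* By (6.1),
$$|\varphi'(z)-\varphi'(z')-\Lambda(z-z')|\le\lambda|z-z'|/10. \tag{6.3}$$
Let $a_*=\varphi'(0)$ and $D=B_{\lambda/4}(a_*)$. For $a\in D$, (6.2) and (6.3) show that both $g-a$ and $\varphi'-a$ wind once on $\partial B_{1/2}$.

Differentiating (5.1) gives
$$g_{\bar z}=\gamma_a(g)\,g_z+\gamma_{\bar a}(g)\,\overline{g_{\bar z}}.$$
Solving for $g_{\bar z}$ puts this in the form (5.2). By Lemma 5.1, each $a\in D$ has exactly one preimage $z(a)\in B_{1/2}$ under $g$, and $z(a)$ is smooth. Let $\zeta(a)\in B_{1/2}$ be the holomorphic inverse of $\varphi'$.

Since $E(z(a))=\varphi'(\zeta(a))-\varphi'(z(a))$, (6.3) gives
$$\tfrac9{10}\lambda|z(a)-\zeta(a)|\le|E(z(a))|\le\tfrac{11}{10}\lambda|z(a)-\zeta(a)|. \tag{6.4}$$
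Moreover,
$$|z(a)-z(a')|\le C/\lambda\quad\text{if }a,a'\in D,\ |a-a'|\le4. \tag{6.5}$$
Indeed, by (6.2) and (6.3), the number $t=\lambda|z(a)-z(a')|$ satisfies $\frac9{10}t\le4+C\log(2+t)$.

Define on $D$
$$b(a)=f(z(a))-a\,z(a)-\gamma(a)\overline{z(a)},\qquad b_0(a)=\varphi(\zeta(a))-a\,\zeta(a).$$
By (5.3),
$$db=-z\,da-\bar z\,d\gamma,\qquad b_0'=-\zeta. \tag{6.6}$$
Let $e=b-b_0$. Using $a=\varphi'(\zeta)$, (6.2) and (6.4), we obtain
$$|e|\le|\varphi(z)-\varphi(\zeta)-\varphi'(\zeta)(z-\zeta)|+|\omega(z)|+3|z|\le C\lambda^{-1}\log^2\lambda+C\le C. \tag{6.7}$$
Since $|\zeta|\le\frac12$, Cauchy's estimates give
$$|b_0''|\le C\lambda^{-1},\qquad|b_0'''|\le C\lambda^{-2}\qquad\text{for }|a-a_*|\le\lambda/5+4. \tag{6.8}$$

*Step 3. The function $e$ is almost discrete harmonic.* Let
$$\mathcal Lq(a)=q(a+4)+q(a-4)+q(a+4i)+q(a-4i)-4q(a).$$
By (6.6) and the periodicity of $\gamma$, the pair $V=\mathcal Lb$, $Z=\mathcal Lz$ solves (5.4). Since $b_0$ is harmonic, (6.8) gives
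$$V=\mathcal Le+O(\lambda^{-2})\quad\text{for }|a-a_*|\le\lambda/5. \tag{6.9}$$

On this disc, put $\delta(a)=\lambda/5-|a-a_*|$. Let $\Theta=\max\delta^2|V|$ be attained at $a_1$, and write $\delta=\delta(a_1)$. We claim that $\Theta\le C$. If $\delta\le48$, this follows from (6.7) and (6.9).

Suppose $\delta>48$. We have $|V|\le4\Theta\delta^{-2}$ on $B_{\delta/2}(a_1)$. Lemma 5.3, with radius $\delta/4$, gives $|Z|\le64\Theta\delta^{-3}$ on $B_{\delta/4}(a_1)$. By (5.4), $V$ is Lipschitz there with constant $128\Theta\delta^{-3}$.

Let $\eta$ be a standard mollifier supported in a disc of radius $\delta/256$. Then
$$|V(a_1)-V*\eta(a_1)|\le\tfrac12\Theta\delta^{-2}.$$
On the other hand, $\|\mathcal L\eta\|_{L^1}\le C\delta^{-2}$. So (6.7) and (6.9) give
$$|V*\eta(a_1)|\le|e*\mathcal L\eta(a_1)|+C\lambda^{-2}\le C\delta^{-2}.$$
Hence $\Theta\le\frac12\Theta+C$, which proves the claim. In particular,
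$$|\mathcal Le|\le C\lambda^{-2}\quad\text{for }|a-a_*|\le\lambda/6. \tag{6.10}$$

*Step 4. Conclusion.* Let $|a-a_*|\le\lambda/12$. Apply Lemma 2.1, with $R=\lfloor\lambda/80\rfloor$, to the real and imaginary parts of $x\mapsto e(a+4x_1+4ix_2)$. By (6.7) and (6.10),
$$|e(a+4)-e(a)|\le C/\lambda.$$
Integrate (6.6) along $[a,a+4]$. Using (6.5), (6.8) and $\gamma(a+4)=\gamma(a)$, we find
$$b(a+4)-b(a)=-4z(a)+O(1/\lambda),\qquad b_0(a+4)-b_0(a)=-4\zeta(a)+O(1/\lambda).$$
Thus $|z(a)-\zeta(a)|\le C/\lambda$, and (6.4) gives $|E(z(a))|\le C$.

Finally, every $z\in B_{1/20}$ equals $z(a)$ for $a=g(z)$. By (6.2) and (6.3), this $a$ satisfies $|a-a_*|\le\lambda/12$. So $|E|\le C$ in $B_{1/20}$. ∎

## 7. Application to the single-source limit

We use the following description of the limit, from [PS1] and [LPS1]. Let $\Gamma$ be the set of symmetric $2\times2$ matrices $A$ for which some $h:\mathbb Z^2\to\mathbb Z$ satisfies
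$$h(x)\ge\tfrac12x\cdot Ax,\qquad Lh(x)\le3\qquad\text{for all }x\in\mathbb Z^2.$$
Then $v$ is a viscosity solution of $D^2v\in\partial\Gamma$ in $\{v>0\}\setminus\{0\}$.

This is equation (5.1) with
$$\gamma(a)=\sup\{\operatorname{tr}A:\ A\in\Gamma,\ A_{11}-A_{22}-2iA_{12}=a\}.$$
We check that $\gamma$ satisfies the hypotheses of Theorem IV.

- We have $\gamma\le3$, because a nonnegative function on $\mathbb Z^2$ cannot have Laplacian bounded above by a negative constant.
- If $A\in\Gamma$ and $A'\le A$, then $A'\in\Gamma$. Hence $\gamma$ is $1$-Lipschitz.
- Adding $\pm(x_1^2-x_2^2)$ or $\pm2x_1x_2$ to $h$ shows that $\gamma$ has periods $4$ and $4i$.
- Since $0\in\Gamma$, the last two properties give $\gamma\ge-2\sqrt2>-3$.

*Proof of Theorem III.* Since $w\in W^{2,p}_{\rm loc}$ for all $p<\infty$, it suffices to bound $D^2w$ almost everywhere. Choose $r_0$ so that $v>0$ in $B_{2r_0}\setminus\{0\}$.

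*Near the source.* The density $s$ is invariant under rotation by a right angle. Averaging (1.2) over the four rotations gives
$$w(z)-w(0)=\frac1{8\pi}\int\log\Big|1-\frac{z^4}{\xi^4}\Big|\,s(\xi)\,dA(\xi).$$
The function $\log|1-\xi^{-4}|$ is integrable over $\mathbb C$. By scaling,
$$|w(z)-w(0)|\le C|z|^2. \tag{7.1}$$

Let $0<|z_0|\le r_0$ and $r=|z_0|/100$. Set
$$u(z)=r^{-2}v(z_0+rz),\qquad H(z)=r^{-2}\Big(w(0)-\frac1{2\pi}\log|z_0+rz|\Big).$$
By (7.1), $|u-H|\le C$ in $B_1$. For $\varphi=4H_z$ we compute
$$\varphi''(z)=-\frac{2r}{\pi(z_0+rz)^3}.$$
So (6.1) holds with $\Lambda=\varphi''(0)$. Theorem IV gives $|D^2w|\le C$ a.e. near $z_0$, with $C$ independent of $z_0$.

*Away from the source.* For $|z|\ge r_0$ the logarithm has bounded Hessian, so it suffices to bound $D^2v$. On $\{v=0\}$ we have $D^2v=0$ a.e.

Let $|z_0|\ge r_0$ and $v(z_0)>0$. Put $t=\operatorname{dist}(z_0,\{v=0\})$ and $r=\frac12\min(t,r_0/10)$. Then
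$$0\le v\le Cr^2\quad\text{in }B_r(z_0).$$
If $t\ge r_0/10$, this holds because $v$ is bounded away from the origin. If $t<r_0/10$, it follows from Harnack's inequality in the disc of radius $4t$ about a nearest zero of $v$, where $v\ge0$ and $|\Delta v|\le3$.

Apply Theorem IV to $r^{-2}v(z_0+rz)$, with $H=0$ and $\Lambda=0$. This gives $|D^2v|\le C$ a.e. near $z_0$, and completes the proof. ∎
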